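\documentclass{amsart}
\usepackage{amsmath,amssymb}
\def\leq{\leqslant}
\def\geq{\geqslant}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Hy}{\mathbb H}
\newcommand{\E}{\mathcal E}
\newcommand{\X}{\mathcal X}
\newcommand{\K}{\mathcal K}
\newcommand{\wa}{\mathbf a}
\newcommand{\wb}{\mathbf b}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Log}{\operatorname{Log}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dimH}{\dim_{\mathrm H}}

\begin{document}

\title[Ending laminations on the punctured torus]{Ending laminations on the punctured torus:\\ H\"older estimates and the dimension\\ of Bers boundaries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a Kleinian punctured torus group is a H\"older continuous function of its end invariants, and hence of its ending lamination for the $d_{\log}$ metric of Zhu and Bonahon. The boundaries of all Bers slices and of the Maskit slice have the same Hausdorff dimension $\delta$, and $1<\delta<2$. The boundary of quasi-Fuchsian space has Hausdorff dimension $2+\delta$, and in particular has measure zero.
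\end{abstract}

\maketitle

Let $S$ be the once-punctured torus. A \emph{punctured torus group} is a discrete faithful representation $\pi_1(S)\to\mathrm{PSL}_2(\C)$, considered up to conjugation, for which the loop around the puncture is parabolic. The quotient $3$--manifold has two ends. Each carries an invariant, which is either a conformal structure on $S$ or a minimal geodesic lamination. A conformal structure is a point of a half-plane, and a minimal lamination is determined by its slope. The two invariants therefore form a point of
\[
\E=\bigl\{(u,v)\in\overline{\Hy^-}\times\overline{\Hy^+};\ u\neq v\bigr\},
\]
where the closures of the lower and upper half-planes are taken in the Riemann sphere. Minsky \cite{Min} proved that each $(u,v)\in\E$ comes from exactly one group $\rho(u,v)$, and that $\rho$ is continuous.

Ending laminations were the leading example of Zhu and Bonahon \cite{ZB} when they began to study the metric space of geodesic laminations without transverse measures. They found that the Hausdorff metric $d_{\mathrm H}$ has Hausdorff dimension $0$. They proposed to replace it by a metric $d_{\log}$, equal to $1/|\log d_{\mathrm H}|$ at small scales, whose dimension is $2$ for the punctured torus \cite{BZ}. We ask here what these metrics say about the $3$--manifolds, and what dimension the laminations have once they are placed in the space of representations.

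The first result makes Minsky's theorem quantitative. Distances in $\E$ are spherical, and distances between representations are measured with any Riemannian metric on the character variety.

\begin{theorem}\label{thm:holder}
The map $\rho$ is H\"older continuous on every compact subset of $\E$.
\end{theorem}

\begin{corollary}\label{cor:dlog}
For each $u\in\Hy^-$ there are $C,\alpha>0$ such that
\[
d\bigl(\rho(u,\lambda),\rho(u,\lambda')\bigr)\leq C\,d_{\log}(\lambda,\lambda')^\alpha
\]
for all laminations $\lambda$, $\lambda'$ of irrational slope. No such estimate holds with $d_{\mathrm H}$ in place of $d_{\log}$.
\end{corollary}

For fixed $u\in\Hy^-$, the groups $\rho(u,v)$ with $v\in\Hy^+$ form a \emph{Bers slice}, which the Bers embedding \cite{Ber} realizes as a bounded domain in $\C$. For rational $u$ they form the \emph{Maskit slice}, a domain in a complex line of the character variety. The boundaries of these domains are Jordan curves \cite{Min}, and are familiar from computer pictures \cite{MSW}. They have a dense set of cusps \cite{Miy}, and spiral to arbitrarily high degree \cite{Goo}. We know of no earlier nontrivial bound on their dimension, nor of a proof that their area is zero.

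\begin{theorem}\label{thm:slices}
There is a number $\delta$, with $1<\delta<2$, which is the Hausdorff dimension of every arc in the boundary of every Bers slice and of the Maskit slice. In particular these boundaries have area zero.
\end{theorem}

The number $\delta$ is the critical exponent of a series defined in Section~\ref{sect:dist}. The four-times punctured sphere has the same Bers slices as $S$, because both surfaces cover the sphere with one puncture and three cone points of order $2$. Theorem~\ref{thm:slices} thus applies to it too.

\begin{theorem}\label{thm:qf}
The punctured torus groups that are not quasi-Fuchsian form a set of Hausdorff dimension $2+\delta$ in the character variety, whose real dimension is $4$. In particular this set has Lebesgue measure zero.
\end{theorem}

Exponential estimates were known in terms of depth in the convex core. They come from the inflexibility theorems of McMullen \cite{McM} and of Brock and Bromberg \cite{BB}, and McMullen proved that the fixed points of pseudo-Anosov maps are hyperbolic. A large continued fraction coefficient brings two laminations very close together without adding much depth, so these results do not give Theorem~\ref{thm:holder}. We need estimates that are uniform over all laminations.

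We obtain them from a Hermitian form, the signed area of the triangle formed by three logarithmic derivatives of traces. It increases along the Farey tessellation. The reason is that the layered ideal triangulation is geometric, a fact that goes back to J\o rgensen and is proved in \cite{Lac,Gue}; see also \cite{ASWY}. This kind of positivity is due to Neumann and Zagier \cite{NZ}, and was used for rigidity by Rivin \cite{Riv} and Choi \cite{Cho}. Here it provides an invariant cone field. A coefficient $a$ then expands by a factor comparable to $a^3$, which reflects the shape of the cusps found by Miyachi \cite{Miy}. The passage from expansion to dimension follows the pattern of Bowen \cite{Bowen} and of Mauldin and Urba\'nski \cite{MU}.

We prove nothing about larger surfaces. There the Bers embedding has no continuous extension to the Thurston boundary \cite{KT}, and we leave open whether Bers boundaries have measure zero.

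\section{Punctured torus groups}\label{sect:groups}

We identify the simple closed curves of $S$ with their slopes in $\mathbb Q\cup\{\infty\}$, which are the vertices of the Farey tessellation. Consider a representation in $\mathrm{SL}_2(\C)$ for which the peripheral loop has trace $-2$, and let $t_r$ be the trace of the curve of slope $r$. If the Farey edge $\{r,s\}$ lies in the triangles $\{r,s,b\}$ and $\{r,s,f\}$, then
\begin{equation}\label{eq:markov}
t_b+t_f=t_rt_s,\qquad t_bt_f=t_r^2+t_s^2 .
\end{equation}
The traces on any one triangle satisfy $x^2+y^2+z^2=xyz$ and determine all the others. The nonzero solutions form a smooth complex surface $\X$; see \cite{Bow}. Where the traces are nonzero, the ratios $x/z$ and $y/z$ are holomorphic coordinates on $\X$.

In a punctured torus group no $t_r$ vanishes, and $\E$ is simply connected. We can therefore lift $\rho$ to a map $\E\to\X$, and choose continuous logarithms $L_r=\log t_r$ on $\E$ that are real on the Fuchsian locus $u=\bar v$. We use the following results of Minsky \cite[Theorems A, B and 4.1]{Min}.

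\begin{theorem}[Minsky]\label{thm:minsky}
The map $\rho$ is a continuous bijection from $\E$ to the set of punctured torus groups. If $u$ and $v$ are real and $|v-u|$ is large, then $t_\infty(u,v)=\pm2\cos(\pi/\omega)$, where $\omega-(v-u)$ is bounded by a universal constant.
\end{theorem}

By Bers' theorem, $\rho$ is holomorphic in the interior of $\E$. By continuity, it is holomorphic in either variable when the other is fixed on the circle. A point of $\E$ with both coordinates on the circle $\mathbb R\cup\{\infty\}$ will be called a \emph{real pair}.

Let $g\in\mathrm{PGL}_2(\Z)$ act on $\E$ by $(u,v)\mapsto(gu,gv)$ if $\det g=1$, and by $(u,v)\mapsto(g\bar u,g\bar v)$ if $\det g=-1$. Naturality of the end invariants gives
\begin{equation}\label{eq:sym}
L_{gr}(gp)=L_r(p)\ \text{ or }\ \overline{L_r(p)}\ \text{ respectively},\qquad
L_r(\bar v,\bar u)=\overline{L_r(u,v)} .
\end{equation}
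In particular $g$ acts through a holomorphic or antiholomorphic automorphism of $\X$. The function $t_\infty(-i,iy)$ is real by \eqref{eq:sym}, and hence is positive. It follows by continuity that $t_r=+2$ whenever $r$ is one of the end invariants.

A Farey edge with a transverse direction has a closed arc of the circle behind it and one ahead of it. The real pair $(u,v)$ \emph{crosses} the edge if $u$ is in the first arc and $v$ is in the second.

\begin{proposition}\label{prop:pos}
One of the two sides, left or right, has the following property. If a real pair crosses the edge $\{r,s\}$, and if $r$ is the endpoint on that side, then $\im(t_r^2/t_s^2)\geq0$.
\end{proposition}

\begin{proof}
First let $u$ and $v$ be the fixed points of a hyperbolic element of $\mathrm{SL}_2(\Z)$. Then $\rho(u,v)$ is the fiber group of a hyperbolic punctured torus bundle. This bundle has a layered ideal triangulation, with one tetrahedron for each Farey edge crossed by $(u,v)$, modulo the monodromy. By \cite{Lac,Gue}, these are all realized as positively oriented hyperbolic tetrahedra.

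The tetrahedron of $\{r,s\}$ has edges of slopes $b,f,r,r,s,s$. The complex $\lambda$--length of the arc of slope $r$ is $t_r$, up to a factor independent of $r$; see \cite{Pen,ASWY}. The shape of the tetrahedron at the edge of slope $f$ is therefore $-(t_r/t_s)^{\pm2}$, where the sign depends only on the side on which $r$ lies. This proves the statement for such pairs. They are dense, and the general case follows by continuity.
\end{proof}

We will work on the compact set of real pairs
\[
\K=[-1,0]\times[1,\infty],
\]
with the Farey triangle $T_0=\{-1,0,\infty\}$ and the map
\[
Z=(L_{-1}-L_\infty,\ L_0-L_\infty)\colon\E\to\C^2 .
\]
This map is injective, and is locally the composition of $\rho$ with a holomorphic chart of $\X$. On a compact subset of $\E$, the distance between $\rho(p)$ and $\rho(p')$ is thus comparable to $|Z(p)-Z(p')|$. Differentials of automorphisms of $\X$ will be expressed in these charts.

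The letters $C$ and $c$ denote positive constants that may change from line to line, and $\asymp$ means equality up to a bounded factor.

\section{A monotone Hermitian form}\label{sect:form}

A \emph{variation} is a function $\ell\colon\mathbb Q\cup\{\infty\}\to\C$ of one of two kinds. A \emph{secant} is given by $\ell_r=L_r(p')-L_r(p)$, where its \emph{base points} $p$ and $p'$ are real pairs. A \emph{tangent} variation has one base point $p$, again a real pair, and is given by $\ell_r=dt_r(V)/t_r$ for some vector $V$ tangent to $\X$ at $\rho(p)$. The \emph{vector} of $\ell$ is
\[
W=(\ell_{-1}-\ell_\infty,\ \ell_0-\ell_\infty)\in\C^2 .
\]
It is $Z(p')-Z(p)$ for a secant, and $dZ(V)$ for a tangent variation.

From now on, the endpoints of a directed edge are called $r$ and $s$ as in Proposition~\ref{prop:pos}, and $b$ and $f$ are the opposite vertices behind and ahead of it. Orient the Farey tessellation so that the triangle ahead is $(s,r,f)$. For a positively oriented triangle $T=(r_1,r_2,r_3)$, set
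\[
H_T(\ell)=\im\bigl(\,\overline{(\ell_{r_2}-\ell_{r_1})}\,(\ell_{r_3}-\ell_{r_1})\bigr).
\]
This is twice the signed area of the triangle $(\ell_{r_1},\ell_{r_2},\ell_{r_3})$ in $\C$. We have $H_{T_0}(\ell)=H(W)$, where $H$ is a Hermitian form of signature $(1,1)$ on $\C^2$ that vanishes on the coordinate axes and satisfies $|H(W)|\leq|W|^2$.

\begin{lemma}\label{lem:mono}
Suppose that the base points of $\ell$ cross the edge $\{r,s\}$, from the triangle $T$ to the triangle $T'$. Then
\begin{equation}\label{eq:rec}
\ell_b+\ell_f-2\ell_s=2P\,(\ell_r-\ell_s),
\end{equation}
where $P$ depends continuously on the base points and $\im P\geq0$. Moreover
\[
H_{T'}(\ell)-H_T(\ell)=2\,(\im P)\,|\ell_r-\ell_s|^2\geq0 .
\]
For a tangent variation, $P=\sigma/(1+\sigma)$ with $\sigma=t_r^2/t_s^2$.
\end{lemma}

\begin{proof}
The real pairs that cross the edge form a connected set. On this set $\im\sigma\geq0$, and $\sigma\neq0,-1$ by \eqref{eq:markov}. Let $\Log$ be the logarithm with imaginary part in $[0,\pi]$. Up to additive constants,
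\[
2(L_r-L_s)=\Log\sigma,\qquad L_b+L_f-2L_s=\Log(1+\sigma)
\]
on this set. For a secant we obtain \eqref{eq:rec} with
\[
P=\frac{\Log(1+\sigma')-\Log(1+\sigma)}{\Log\sigma'-\Log\sigma},
\]
which is to be read as $\sigma/(1+\sigma)$ if $\sigma=\sigma'$. For a tangent variation we differentiate \eqref{eq:markov}.

If $\sigma$ and $\sigma'$ are not real, $P$ is the average of $e^\zeta/(1+e^\zeta)$ along a segment of the strip $0<\im\zeta<\pi$, and so $\im P>0$. By continuity $\im P\geq0$ in all cases. Finally $T'=(s,r,f)$ and $T=(r,s,b)$, so that
\[
H_{T'}(\ell)-H_T(\ell)=\im\bigl(\,\overline{(\ell_r-\ell_s)}\,(\ell_f+\ell_b-2\ell_s)\bigr).\qedhere
\]
\end{proof}

A single tetrahedron can be flat. The next lemma shows that four consecutive ones always give a definite increase.

\begin{lemma}\label{lem:strict}
There are constants $c_0,\eta_0\in(0,1)$ with the following property. Let $e_1$, $e_2$, $e_3$, $e_4=\{-1,0\}$ be consecutive edges leading from a triangle $T$ to $T_0$. Let $\ell$ be a variation whose base points lie in $\K$, cross these edges, and are at distance at most $\eta_0$ from each other. Then
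\[
H_{T_0}(\ell)-H_T(\ell)\geq c_0|W|^2 .
\]
\end{lemma}

\begin{proof}
There are finitely many choices for the edges, and the base points range over a compact set. By \eqref{eq:rec}, the left-hand side is a Hermitian form in $W$ that depends continuously on the four coefficients $P$. It therefore suffices to show that it is positive for a nonzero tangent variation, based at a point $(u,v)$.

Suppose that it vanishes. Call an edge \emph{flat} if its $\sigma$ is real. By Lemma~\ref{lem:mono}, $\ell$ takes the same value at the two ends of each $e_i$ that is not flat. Since $\ell$ is not constant on any Farey triangle, two consecutive edges cannot both be non-flat.

They cannot both be flat either. Otherwise the three shear coordinates of an ideal triangulation of $S$ would be real, and $\rho(u,v)$ would preserve a plane in hyperbolic space. The quotient of this plane would be a surface with free fundamental group of rank $2$ and with a null-homologous peripheral loop, that is, a punctured torus. The group would then be Fuchsian, whereas $(u,v)$ is a real pair.

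Consequently one of $e_2$, $e_3$ is a flat edge $\{r,s\}$ between two non-flat ones. Both $\ell_b$ and $\ell_f$ belong to $\{\ell_r,\ell_s\}$, and $\ell_r\neq\ell_s$. Equation \eqref{eq:rec} gives $P\in\{0,\frac12,1\}$, which forces $\sigma=1$. The group is then invariant under the reflection $g\in\mathrm{PGL}_2(\Z)$ that exchanges $r$ and $s$ and fixes $b$ and $f$. By \eqref{eq:sym}, this means that $\rho(u,v)=\rho(gv,gu)$, and hence $u=gv$. But $r$ and $s$ lie in $[-1,0]$, so $v$ belongs to the open arc ahead of the edge. This arc is preserved by $g$ and does not contain $u$, a contradiction.
\end{proof}

We fix the cone
\[
\mathcal C=\{W\in\C^2;\ H(W)\geq c_0|W|^2\}.
\]

\begin{lemma}\label{lem:transv}
Each rational $r\in[1,\infty]$ has a neighborhood $J$ in $[1,\infty]$ with the following property. If a variation has its base points in $\{u\}\times J$ for some $u\in[-1,0]$, and if $W\in\mathcal C$, then $|W|\leq C|\ell_r|$, where $C$ depends only on $r$.
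\end{lemma}

\begin{proof}
If not, we can normalize and pass to a limit. This gives a tangent variation, based at some $(u,r)$, with $H(W)>0$ and $\ell_r=0$.

Go from $T_0$ to the first triangle with vertex $r$, and then turn around $r$ through infinitely many triangles $\{r,s_j,s_{j+1}\}$. The pair $(u,r)$ crosses all the edges on this path. On the curve $t_r=2$ of $\X$, Equation \eqref{eq:markov} shows that the $t_{s_j}$ form an arithmetic progression of difference $\pm2i$. Our variation is tangent to this curve, so $dt_{s_j}$ does not depend on $j$, and $\ell_{s_j}\to0$. Thus $H_T(\ell)$ tends to $0$ along the path. Since it is nondecreasing, $H(W)\leq0$, a contradiction.
\end{proof}

\section{Continued fractions}\label{sect:cf}

For an integer $a\geq1$, let $g_a(z)=1/(z-a)$ and $I(a)=[a,a+1]$. This element of $\mathrm{PGL}_2(\Z)$ sends $[-1,0]\times I(a)$ into $\K$. The triangle $g_a^{-1}T_0=\{a-1,\infty,a\}$ is reached from $T_0$ through the $a$ edges $\{j,\infty\}$ with $0\leq j<a$.

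For a word $\wa=(a_1,\dots,a_k)$ of length $|\wa|=k\geq0$, set
\[
g_\wa=g_{a_k}\cdots g_{a_1},\qquad I(\wa)=g_\wa^{-1}[1,\infty],\qquad \Pi(\wa)=\prod_{n=1}^k(1+a_n).
\]
The intervals $I(\wa)$ and $g_\wa[-1,0]$ have spherical length at most $C2^{-k}$. For $p\in[-1,0]\times I(\wa)$, we write $p_n=g_{a_n}\cdots g_{a_1}p\in\K$. If the first coordinate of $p$ is irrational, its continued fraction expansion defines $a_n$ for all $n\leq0$, and hence $p_n\in\K$ for all $n<0$.

A variation with base points in $[-1,0]\times I(\wa)$ is transported in the same way, and we write $W_n$ for its successive vectors. For a secant, $W_n=Z(p_n')-Z(p_n)$. Each $g_a$ reverses the orientation of the triangles and conjugates the values of $\ell$, and the two resulting sign changes in $H$ cancel. Lemma~\ref{lem:mono} therefore gives
\begin{equation}\label{eq:mono}
H(W_{n-1})\leq H(W_n),
\end{equation}
and Lemma~\ref{lem:strict} gives
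\begin{equation}\label{eq:strict}
H(W_{n-4})+c_0|W_n|^2\leq H(W_n)
\end{equation}
provided that the base points at step $n$ are $\eta_0$--close.

A secant is \emph{vertical} if its base points lie in $\K$ and have the same first coordinate $u$. Suppose that $u$ is irrational. As $n\to-\infty$, the distance between $p_n$ and $p_n'$ tends to $0$, and so does $W_n$. By \eqref{eq:mono} all the $H(W_n)$ are nonnegative, and \eqref{eq:strict} shows that
\begin{equation}\label{eq:cone}
W_n\in\mathcal C\quad\text{whenever $p_n$ and $p_n'$ are $\eta_0$--close.}
\end{equation}
Our estimates for vertical secants will be uniform in $u$, and extend to rational $u$ by continuity. We will not mention this again.

\begin{lemma}\label{lem:fan}
Let $p,p',q\in[-1,0]\times I(a)$. Let $W_0$ and $W_1$ be the vectors of the secant based at $p$ and $p'$, and let $A$ be the differential of $g_a$ at $q$. Let $\eta$ be the sum of the diameters of $Z(\{p,p',q\})$ and $Z(\{p_1,p_1',q_1\})$. With constants independent of $a$:
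\begin{enumerate}
\item $\|A\|\leq Ca^3$ and $|W_1|\leq Ca^3|W_0|$;
\item $|W_1-AW_0|\leq Ca^3\eta\,|W_0|$;
\item $|AV|\geq ca^3|V|$ for $V\in\mathcal C$, and $|W_1|\geq ca^3|W_0|$ if the secant is vertical.
\end{enumerate}
\end{lemma}

\begin{proof}
For bounded $a$ this follows from Taylor's formula, since $g_a$ acts by a diffeomorphism and the points range over a compact set. So assume that $a$ is large. Then $p$, $p'$, $q$ are near $[-1,0]\times\{\infty\}$, and their images are near $\{0\}\times[1,\infty]$.

Write $t_\infty=2\cos\vartheta$ and $\epsilon=\vartheta^2$, and define
\[
\mu=\frac1\vartheta\arctan\frac{t_0\sin\vartheta}{t_0\cos\vartheta-t_{-1}} .
\]
Where $t_\infty=2$ we have $t_0-t_{-1}=\pm2i$ and $\mu=t_0/(\pm2i)$. The formula is even in $\vartheta$. It follows that $(\epsilon,\mu)$ is a holomorphic chart of $\X$ near $\rho([-1,0]\times\{\infty\})$. Define $\mu_+$ by the same formula, with $t_0$ and $t_{-1}$ replaced by $t_{a-1}$ and $t_a$. By \eqref{eq:sym}, the complex conjugates of $\epsilon(p)$ and $\mu_+(p)$ are the coordinates of $\rho(p_1)$ in a fixed chart near $\rho(\{0\}\times[1,\infty])$. In particular $\mu$ and $\mu_+$ are bounded.

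The traces satisfy $t_{j+1}+t_{j-1}=2t_j\cos\vartheta$. By the definitions of $\mu$ and $\mu_+$, the sequence $(t_j)$ is proportional both to $\sin((j+\mu)\vartheta)$ and to $\sin((a-1-j+\mu_+)\vartheta)$. Hence $(a-1+\mu+\mu_+)\vartheta$ is a multiple of $\pi$. Theorem~\ref{thm:minsky} allows us to take $\vartheta=\pi/(a+O(1))$, so this multiple is $\pi$. We have shown that
\[
\epsilon=\pi^2/\omega^2,\qquad\text{where }\ \omega=a-1+\mu+\mu_+ .
\]
The same relation holds at all nearby points of $\X$. Taking differences between $p'$ and $p$,
\begin{equation}\label{eq:fan}
\Delta\mu_+=-\frac{\omega^2\omega'^2}{\pi^2(\omega+\omega')}\,\Delta\epsilon-\Delta\mu .
\end{equation}
The differential at $q$ is given by the same formula with $\omega=\omega'=\omega(q)$.

The coefficient of $\Delta\epsilon$ has modulus $\asymp a^3$, and differs from the one at $q$ by $O(a^2\eta)$. This gives (1) and (2) in the new charts. These are related to $Z$ by fixed smooth changes of coordinates, so (1) and (2) hold as stated.

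For (3), a vertical secant has $W_0\in\mathcal C$ by \eqref{eq:cone}. Lemma~\ref{lem:transv} with $r=\infty$ gives $|W_0|\leq C|\Delta\epsilon|$. Then \eqref{eq:fan} shows that $|\Delta\mu_+|\geq ca^3|W_0|$ for large $a$. The argument for $V$ is the same.
\end{proof}

\begin{lemma}\label{lem:growth}
There is $\gamma\in(0,1)$ such that $|W_k|\geq c\,\Pi(\wa)^\gamma|W_0|$ for every word $\wa$ of length $k$ and every vertical secant with base points in $[-1,0]\times I(\wa)$.
\end{lemma}

\begin{proof}
There is a constant $k_0$ such that $p_n$ and $p_n'$ are $\eta_0$--close for all $n\leq k-k_0$. In this range $H(W_n)\asymp|W_n|^2$ by \eqref{eq:cone}, and $H(W_{n-4})\leq(1-c_0)H(W_n)$ by \eqref{eq:strict}. Using Lemma~\ref{lem:fan}(3) for the last $k_0$ steps, we find $\Lambda>1$ such that
\[
|W_k|\geq c\,\Lambda^k|W_0| .
\]
Using it for all the steps, we also find that $|W_k|\geq C^{-k}\,\Pi(\wa)\,|W_0|$. Choose $\gamma$ so small that $\Lambda^{1-\gamma}\geq C^\gamma$, and take the geometric mean of the two inequalities with weights $1-\gamma$ and $\gamma$.
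\end{proof}

\section{H\"older continuity}\label{sect:holder}

\begin{proposition}\label{prop:holderK}
For $u\in[-1,0]$, the maps $v\mapsto Z(u,v)$ are uniformly H\"older continuous on $[1,\infty]$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:fan}(3), the oscillation of $Z(u,\cdot)$ on $I(a)$ is $O(a^{-3})$. Its oscillation on $[j,\infty]$ is therefore $O(j^{-2})$. Every interval of $[1,\infty]$ bounded by a Farey edge has the form $g_\wa^{-1}[j,\infty]$ with $j\geq1$. By Lemma~\ref{lem:growth}, the oscillation on it is at most $C(j\,\Pi(\wa))^{-\gamma}$.

Call $m+n$ the height of the reduced fraction $m/n$. The endpoints of the above interval have height at most $2j\,\Pi(\wa)$. Now cut $[1,\infty]$ at all fractions of height at most $Q$. Each piece is bounded by a Farey edge, has spherical length at least $c/Q^2$, and has an endpoint of height greater than $Q/2$. The oscillation on it is thus $O(Q^{-\gamma})$. Two points at distance at most $c/Q^2$ lie in the same piece or in adjacent pieces. This gives the exponent $\gamma/2$.
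\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:holder}]
By \eqref{eq:sym}, it suffices to show that each $t_r$ is H\"older continuous in $v$, uniformly near any given point $(u_0,v_0)$ of $\E$.

First restrict to real pairs. Consider a small one-sided neighborhood of $u_0$ and one of $v_0$. The Farey path between them cannot turn around a single vertex forever in both directions, since $u_0\neq v_0$. At a place where it switches from one side to the other, we find an element of $\mathrm{PGL}_2(\Z)$ that carries the product of the two neighborhoods into $\K$. So a neighborhood of $(u_0,v_0)$ among real pairs is covered by four translates of $\K$, and Proposition~\ref{prop:holderK} applies.

Next let $u$ be real and $v$ arbitrary. A bounded holomorphic function on a half-disk, continuous on its closure and H\"older on the diameter, is H\"older on every smaller concentric half-disk, with uniform constants. Together with Cauchy's estimate, this settles the case of real $u$.

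In general, choose a compact neighborhood $N$ of $v_0$. Choose also a Jordan domain $U\subset\Hy^-$ whose closure misses $N$ and whose boundary contains an arc $J$ of the circle, with $u_0$ in $U$ or in the interior of $J$. For $v,v'\in N$, the function $u\mapsto t_r(u,v)-t_r(u,v')$ is holomorphic and uniformly bounded on $U$. It is $O(d(v,v')^\alpha)$ on $J$, for some $\alpha>0$. By the two-constants theorem it is $O(d(v,v')^{\alpha\theta})$ near $u_0$, where $\theta>0$ is a lower bound for the harmonic measure of $J$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:dlog}]
On the laminations carried by a train track, $d_{\log}$ is comparable to the combinatorial distance \cite[Corollary~5]{ZB}. In the standard train tracks of $S$, an edge path of length $n$ determines the slope of a leaf that realizes it up to $O(1/n)$; see \cite[\S2]{BZ}. The slope is therefore a Lipschitz function for $d_{\log}$, and the first statement follows from Theorem~\ref{thm:holder}.

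The metric $d_{\mathrm H}$ has Hausdorff dimension $0$ \cite[Theorem~1]{ZB}, and so does any H\"older image of it. But the $\rho(u,\lambda)$ fill a Jordan curve, up to a countable set.
\end{proof}

\section{Bounded distortion}\label{sect:dist}

Let $D(\wa)$ be the maximum of the norm of the differential of $g_\wa$ on $[-1,0]\times I(\wa)$.

\begin{proposition}\label{prop:dist}
For every word $\wa$ of length $k$, and every vertical secant with base points in $[-1,0]\times I(\wa)$,
\[
|W_k|\asymp D(\wa)\,|W_0| ,
\]
with constants independent of the word and of the secant.
\end{proposition}

\begin{proof}
Let $p\neq p'$ be the base points. Take any $q\in[-1,0]\times I(\wa)$ with irrational first coordinate, and let $A_n$ be the differential of $g_{a_{n+1}}$ at $q_n$. Choose $V_0\neq0$ with $H(V_0)\geq0$, and set $V_{n+1}=A_nV_n$. We compare the growth of $V_n$ with that of $W_n$.

The points $p_n$, $p_n'$, $q_n$ are within $C(2^{-n}+2^{n-k})$ of each other. Let $\varepsilon_n$ be the quantity $\eta$ of Lemma~\ref{lem:fan} for these three points. By Theorem~\ref{thm:holder}, $\varepsilon_n$ is exponentially small in $\min\{n,k-n\}$. Call $n$ \emph{central} if this minimum exceeds a large constant. For central $n$, the vectors $V_n$ and $W_n$ lie in $\mathcal C$, by \eqref{eq:strict} and \eqref{eq:cone}.

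The complex lines on which $H$ is positive form a disk, which we endow with its hyperbolic metric. The lines of $\mathcal C$ form a compact subset of it. By \eqref{eq:mono}, each antilinear map $A_n$ sends the disk into itself, and so does not increase distances. By \eqref{eq:strict}, the composition of four consecutive $A_n$ sends the disk into the compact subset, and so contracts distances by a uniform factor $\kappa<1$.

For central $n$, let $d_n$ be the distance between the lines of $V_n$ and $W_n$. By Lemma~\ref{lem:fan}, the lines of $W_{n+1}$ and $A_nW_n$ are at distance $O(\varepsilon_n)$. Hence
\[
d_{n+4}\leq\kappa\,d_n+C(\varepsilon_n+\varepsilon_{n+1}+\varepsilon_{n+2}+\varepsilon_{n+3})
\]
in the central range. Since the $d_n$ are bounded, their sum is bounded independently of $k$. Lemma~\ref{lem:fan} also shows that the ratios $|W_{n+1}|/|W_n|$ and $|V_{n+1}|/|V_n|$ are both $\asymp a_{n+1}^3$, and that they differ by $O(a_{n+1}^3(d_n+\varepsilon_n))$. Their products over the central indices are therefore comparable.

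Only boundedly many indices remain. For these, $|W_{n+1}|/|W_n|\asymp a_{n+1}^3$ and $|V_{n+1}|/|V_n|\leq Ca_{n+1}^3$. We conclude that
\[
|V_k|/|V_0|\leq C\,|W_k|/|W_0| .
\]
Taking for $V_0$ the two coordinate vectors, and letting $q$ vary, gives $D(\wa)\leq C|W_k|/|W_0|$.

For the opposite inequality, start from a vector $V_{-4}\neq0$ at $q_{-4}$ with $H(V_{-4})\geq0$. Then $V_n\in\mathcal C$ for all $n\geq0$, so that $|V_{n+1}|/|V_n|\asymp a_{n+1}^3$ for the remaining indices too. Hence $|W_k|/|W_0|\leq C|V_k|/|V_0|\leq CD(\wa)$.
\end{proof}

Combining this with Lemmas~\ref{lem:fan} and~\ref{lem:growth}, and writing $\wa a$ for the word $\wa$ followed by the letter $a$, we get
\begin{equation}\label{eq:D}
D(\wa a)\asymp a^3D(\wa),\qquad D(\wa)\geq c\,\Pi(\wa)^\gamma\geq c\,2^{\gamma|\wa|}.
\end{equation}
We can now define
\[
\delta=\inf\Bigl\{s>0;\ \sum_\wa D(\wa)^{-s}<\infty\Bigr\},\qquad
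\Sigma_k(s)=\sum_{|\wa|=k}D(\wa)^{-s}.
\]
By \eqref{eq:D}, $\delta$ is finite. Moreover $\Sigma_k(s)\to0$ if $s>\delta$, and $\sup_k\Sigma_k(s)=\infty$ if $s<\delta$.

\section{The Hausdorff dimension of a slice}\label{sect:slice}

Let $\Omega\subset\Hy^-$ be the half-disk with diameter $[-1,0]$. For $u\in\Omega$, let $\theta(u)$ be the harmonic measure of the diameter seen from $u$, and set $\theta=1$ on the diameter. For $u\in\overline\Omega$, consider the arc
\[
\Gamma_u\colon[1,\infty]\to\C^2,\qquad \Gamma_u(v)=Z(u,v).
\]

\begin{lemma}\label{lem:upper}
For $u\in\Omega\cup[-1,0]$, we have $\diam\Gamma_u(I(\wa))\leq C\,D(\wa)^{-\theta(u)}$. In particular $\dimH\Gamma_u\leq\delta/\theta(u)$.
\end{lemma}

\begin{proof}
For real $u$, the estimate follows from Proposition~\ref{prop:dist}, since $W_k$ is bounded. It extends to $\Omega$ by the two-constants theorem, applied to the uniformly bounded holomorphic maps $u\mapsto Z(u,v)-Z(u,v')$. For each $k$, the $I(\wa)$ with $|\wa|=k$ cover all but countably many points of $[1,\infty]$. This gives the bound on the dimension.
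\end{proof}

\begin{lemma}\label{lem:lower}
If $\sup_k\Sigma_k(s)=\infty$, then $\dimH\Gamma_u>s$ for every $u\in\overline\Omega$.
\end{lemma}

\begin{proof}
Take a finite family of words of the same length for which the sum of the $D^{-s}$ is very large. Discard the boundedly many words with $D\leq1$. Then list the intervals $I(\wa)$ from left to right, and keep every other one, choosing the better half. We obtain words $\wb_1,\dots,\wb_m$ whose intervals are disjoint, and such that the numbers $x_i=1/(2D(\wb_i))<1$ satisfy $\sum x_i^s>1$.

Each sequence $(i_j)\in\{1,\dots,m\}^{\mathbb N}$ defines a point $v$, whose continued fraction expansion is $\wb_{i_1}\wb_{i_2}\cdots$. Suppose that the sequences of $v$ and $v'$ agree exactly up to the index $n$. Apply $g_{\wb_{i_1}},\dots,g_{\wb_{i_n}}$ in turn to $(u,v)$ and $(u,v')$.

The first coordinates stay in $\overline\Omega$ and approach $[-1,0]$ exponentially fast. The second coordinates are exponentially close to each other until near the end. Thus, at all but a bounded number of the steps, both points are very close to one point of $[-1,0]\times I(\wb_{i_j})$. At such a step, the distance between their images under $Z$ is multiplied by at most $2D(\wb_{i_j})$. At the other steps it is multiplied by at most a constant.

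At the end, the second coordinates lie in two different intervals $I(\wb_i)$. The distance is then bounded below, by compactness and the injectivity of $Z$. Hence
\[
|\Gamma_u(v)-\Gamma_u(v')|\geq c\,x_{i_1}\cdots x_{i_n}.
\]
The product on the right defines a metric on $\{1,\dots,m\}^{\mathbb N}$, whose Hausdorff dimension is the solution $s'>s$ of $\sum x_i^{s'}=1$. We have shown that this space is a Lipschitz image of a subset of $\Gamma_u$.
\end{proof}

\begin{lemma}\label{lem:length}
We have $\sup_k\Sigma_k(1)=\infty$.
\end{lemma}

\begin{proof}
The idea is that every piece of the arc contains a cusp of comparable size. For a large integer $N$, set $v_\pm=2\pm1/N$. Apply Theorem~\ref{thm:minsky} after the change of variable $z\mapsto-1/(z-2)$. It gives, uniformly in $u\in[-1,0]$,
\[
t_2(u,2)=2,\qquad t_2(u,v_\pm)=2-\pi^2N^{-2}+O(N^{-3}).
\]
Hence $|\Gamma_u(v_\pm)-\Gamma_u(2)|\geq cN^{-2}$. On the other hand, \eqref{eq:cone} and Lemma~\ref{lem:transv} with $r=2$ give $|\Gamma_u(v_+)-\Gamma_u(v_-)|\leq CN^{-3}$.

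Now fix $u\in[-1,0]$ and a word $\wa$. Let $P_-$, $P_0$, $P_+$ be the images of $v_-$, $2$, $v_+$ under $\Gamma_u\circ g_\wa^{-1}$. By Proposition~\ref{prop:dist},
\[
|P_--P_0|+|P_0-P_+|-|P_--P_+|\geq(cN^{-2}-CN^{-3})/D(\wa).
\]
Fix $N$ so that the right-hand side is positive. The chord of the subarc $\Gamma_u(I(\wa))$ has length at most $C/D(\wa)$. The length of this subarc is therefore at least $1+c$ times that of its chord, with $c>0$ independent of $\wa$.

If the $\Sigma_k(1)$ were bounded, Lemma~\ref{lem:upper} would show that the arc $\Gamma_u$ has finite $1$--dimensional Hausdorff measure, that is, finite length. At almost every point of a rectifiable arc, the ratio of length to chord tends to $1$ for subarcs that shrink to this point. One such point has an irrational parameter, and so lies in subarcs $\Gamma_u(I(\wa))$ with $|\wa|\to\infty$. This is a contradiction.
\end{proof}

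\begin{proposition}\label{prop:dim}
Let $u\in\overline{\Hy^-}$, and let $J$ be a nontrivial interval of the circle that does not contain $u$. Then $\dimH\rho(\{u\}\times J)=\delta$. Moreover $\delta>1$.
\end{proposition}

\begin{proof}
Let $v$ be an irrational interior point of $J$. Its continued fraction expansion provides elements $g\in\mathrm{PGL}_2(\Z)$ such that $g^{-1}[1,\infty]$ contains $v$, and such that the complement of $g^{-1}[-1,0]$ shrinks to $v$. Eventually $g$ carries $u$ to a point $u'\in\Omega\cup[-1,0]$, and $\theta(u')$ tends to $1$. The part of $\rho(\{u\}\times J)$ parametrized by $g^{-1}[1,\infty]$ is bi-Lipschitz equivalent to $\Gamma_{u'}$.

Lemma~\ref{lem:lower} shows that this part has dimension at least $\delta$. Given $\theta_0<1$, countably many such parts with $\theta(u')\geq\theta_0$ cover all the irrational interior points of $J$. By Lemma~\ref{lem:upper}, the total dimension is at most $\delta/\theta_0$. It is therefore equal to $\delta$. By Lemmas~\ref{lem:lower} and~\ref{lem:length}, it is greater than $1$.
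\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:slices}]
For the Maskit slice, the dimension is $\delta$ by Proposition~\ref{prop:dim}.

Let $u\in\Hy^-$, and let $\Phi\colon\Hy^+\to\C$ be the corresponding Bers embedding. It is a bounded univalent function \cite{Ber}. The holonomy of projective structures is a nonconstant holomorphic map $\mathrm{hol}\colon\C\to\X$ with $\mathrm{hol}\circ\Phi=\rho(u,\cdot)$. Such a map has finite order at each point. Hence there are $c,m>0$ such that $\diam\mathrm{hol}(E)\geq c(\diam E)^m$ for every connected subset $E$ of the bounded set $\Phi(\Hy^+)$. By Theorem~\ref{thm:holder}, $\Phi$ is then H\"older continuous on the closed half-plane, for the spherical metric.

The map $\mathrm{hol}$ is an immersion outside a discrete set, and so preserves Hausdorff dimension. By Proposition~\ref{prop:dim}, every arc of the boundary of the slice has dimension $\delta>1$.

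Finally, if the Riemann map of a bounded simply connected domain is H\"older continuous, the boundary of the domain has Hausdorff dimension less than $2$; see \cite{SS,JM}. Applied to $\Phi$, this gives $\delta<2$.
\end{proof}

\section{The boundary of quasi-Fuchsian space}\label{sect:qf}

We begin with the groups that have a lamination at both ends.

\begin{lemma}\label{lem:double}
The image under $\rho$ of the set of real pairs has Hausdorff dimension at most $2\delta$.
\end{lemma}

\begin{proof}
Fix $s>\delta$ and a small $\varepsilon>0$. We first cover the irrational points of $[1,\infty]$ by $O(\varepsilon^{-s})$ intervals, on each of which the oscillation of $Z(u,\cdot)$ is $O(\varepsilon)$ for every $u\in[-1,0]$.

Call a word \emph{short} if $D\leq1/\varepsilon$. Each irrational point lies in some $I(\wa a)$ such that $\wa$ is short and $\wa a$ is not. Fix a short word $\wa$. By \eqref{eq:D}, the letters $a$ in question are at least equal to some integer $j\asymp(\varepsilon D(\wa))^{-1/3}$. For $a\geq j$, the oscillation on $I(\wa a)$ is at most $Ca^{-3}/D(\wa)$. Each of these bounds is $O(\varepsilon)$, and their sum is $O(j\varepsilon)$. These intervals are consecutive, so they can be grouped into $O(j)$ intervals with oscillation $O(\varepsilon)$. Since $s>1$, the total number of intervals is at most
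\[
C\sum_{\wa\text{ short}}(\varepsilon D(\wa))^{-1/3}\leq C\sum_\wa(\varepsilon D(\wa))^{-s}\leq C\varepsilon^{-s}.
\]

The map $(u,v)\mapsto(-1/v,-1/u)$ preserves $\K$, and by \eqref{eq:sym} it comes from a diffeomorphism of $\X$. So there is a similar cover in the variable $u$. Taking products and closures, we cover $Z(\K)$ by $O(\varepsilon^{-2s})$ sets of diameter $O(\varepsilon)$. This proves that $\dimH\rho(\K)\leq2\delta$, and the translates of $\K$ cover all real pairs.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:qf}]
Since $2\delta<2+\delta$, Lemma~\ref{lem:double} and the symmetry \eqref{eq:sym} reduce the problem to the groups $\rho(u,v)$ with $u\in\Hy^-$ and $v$ on the circle. Those with rational $v$ form a set of dimension $2$.

Fix $\theta_0<1$. As in the proof of Proposition~\ref{prop:dim}, the remaining pairs are covered by countably many translates of sets $U\times[1,\infty]$, where $U\subset\Omega$ is a closed disk on which $\theta\geq\theta_0$. On such a set, $Z$ is uniformly Lipschitz in $u$, by Cauchy's estimate. By Lemma~\ref{lem:upper}, $Z(U\times I(\wa))$ is therefore covered by $O(D(\wa)^{2\theta_0})$ sets of diameter $O(D(\wa)^{-\theta_0})$. Summing over the words of length $k$ and letting $k\to\infty$, we see that the dimension is at most $2+\delta/\theta_0$. This gives the upper bound.

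For the lower bound, the projective structures on $S$ with parabolic holonomy at the puncture form a holomorphic line bundle over $\Hy^-$. The boundaries of the Bers slices form a subset of this bundle that meets every fiber in a set of dimension $\delta$. By Marstrand's slicing theorem \cite[Chapter~7]{Fal}, this subset has dimension at least $2+\delta$. The holonomy map from the bundle to $\X$ is holomorphic and has an open set in its image. It is thus locally biholomorphic outside a complex curve, and the image of the subset also has dimension at least $2+\delta$.
\end{proof}

\end{document}
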